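# Subquadratic Matroid Intersection with Real Weights via Predicted Duals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many rank queries are needed for weighted matroid intersection on $n$ elements. The subquadratic algorithms known to us require small integer weights. We remove this requirement with an idea from learning-augmented matching: a dual solution that is right on most elements leaves few augmentations to do, however wrong it is on the others. We prove three results.

1. Given a predicted dual that differs from an optimal one in $k$ coordinates, the problem can be solved with $\tilde O(n^{3/2}+nk)$ queries.
2. An adequate prediction can be computed from the instance itself. This gives a deterministic, strongly polynomial algorithm that makes $\tilde O(n^{1.9})$ queries for arbitrary real weights.
3. For rank $r$ and integer weights of magnitude at most $W$, $\tilde O(n\sqrt r\log(2W))$ queries suffice.

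## 1 Introduction

Weighted matroid intersection asks for a heaviest set that is independent in each of two matroids. It contains weighted bipartite matching, optimal arborescences and the packing of spanning trees. The matroids are given by oracles, and the usual measure of cost is the number of queries.

The classical algorithms perform up to $r$ augmentations, where $r$ is the largest size of a common independent set. Each augmentation may search the whole ground set, so for $r=\Theta(n)$ this approach does not go below $n^2$ queries. The barrier has been broken for the unweighted problem [CLSSW19] and, by scaling, for small integer weights [Tu22]. Scaling does not help with general weights. Already the weights $2^1,\dots,2^n$, which ask for a lexicographically best solution, have $n$ scales.

A different way to avoid augmentations comes from algorithms with predictions. Chen, Silwal, Vakilian and Zhang [CSVZ22] observed that if a feasible dual for bipartite matching is wrong at only $k$ vertices, then its tight edges contain a matching that is at most $k$ edges short of perfect. One unweighted computation and $k$ shortest paths then finish the job. The size of the errors plays no role, which is the property a strongly polynomial algorithm needs. This suggests two questions:

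(i) Does the argument extend to matroids given by an oracle?

(ii) Can an algorithm make its own prediction cheaply enough to break the quadratic barrier for all weights?

### 1.1 Our Results

We answer both questions positively.

> *Does the argument extend to matroids given by an oracle?*

**Theorem 1.1** (Informal; see Theorem 3.1). *Given a predicted dual $\hat y$, weighted matroid intersection can be solved with $\tilde O(n^{3/2}+n\|\hat y-y^*\|_0)$ rank queries, where $y^*$ is any optimal dual.*

The proof needs shortest paths in the exchange graph with nearly linearly many queries. The same subroutine improves Tu's bound for integer weights from $\tilde O(nr^{3/4}\log(2W))$ to $\tilde O(n\sqrt r\log(2W))$ (Corollary 3.5).

> *Can an algorithm make its own prediction?*

This is our main result. It assumes no advice and no input distribution.

**Theorem 1.2** (Informal; see Corollary 4.2). *Weighted matroid intersection with arbitrary real weights can be solved deterministically, in strongly polynomial time, with $\tilde O(\min\{nr,\,n^{1.9}\})$ rank queries.*

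The best earlier bound we know that is independent of the weights is $\tilde O(nr^{3/2})$. It follows by running Frank's algorithm [Fra81] with the shortest path routine of [Tu22], and it is $\tilde O(n^{2.5})$ for $r=\Theta(n)$.

Our bounds count rank queries. We do not claim subquadratic running time, or a subquadratic bound for the weaker independence oracle.

### 1.2 Related Work

**Algorithms with predictions.** Dinitz et al. [DILMV21] introduced learned duals for matching, and [CSVZ22] replaced their $\ell_1$ error by the $\ell_0$ error. Sakaue and Oki [SO22] warm-start weighted matroid intersection with a bound in terms of the $\ell_\infty$ error, which depends on the scale of the weights.

**Matroid intersection.** Frank's weight-splitting algorithm uses $O(nr^2)$ queries. Scaling algorithms appear in [FZ95, SI95], and the cutting plane method of [LSW15] uses $\tilde O(n^2\log(2W))$ queries. For the unweighted problem, $\tilde O(n\sqrt r)$ rank queries suffice [CLSSW19], and subquadratically many independence queries suffice [BBMN21]. The closest work to ours is [Tu22].

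**Real weights.** Our outer loop follows Tardos [Tar85], who solves rounded instances to obtain permanent information about the optimum. For shortest paths with negative real weights, the classical strongly polynomial bound was beaten only recently [Fin24, HLLZ26]. We do not use those algorithms.

**Borrowed tools.** Finding exchanges by binary search is from [CLSSW19, Ngu19]. Our shortest path routine combines it with Eppstein's dynamic closest pair method [Epp95]. The scaling step is that of [SI95, Tu22]. Augmenting an average of many bases goes back to Cunningham [Cun84]. Letting each element absorb a little flow, and charging the flow that gets stuck to the smaller side of a cut, is the idea behind expander pruning [SW19]. Our spanning forests come from Räcke's reweighting argument [Räc08].

### 1.3 Organization

Section 2 fixes notation. Section 3 shows how to use a prediction, and Section 4 shows how to compute one. The longer proofs are in Appendices A and B.

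## 2 Preliminaries

**Notation.** The input consists of matroids $M_1,M_2$ on a set $E$ of size $n$ and weights $w\in\mathbb R^E$. We write $a(S)=\sum_{e\in S}a(e)$, and $\|a\|$ is the $\ell_\infty$ norm. The notation $\tilde O$ hides powers of $\log n$. Let $N$ be the least power of two with $N\ge 32n$. When we pass to minors, $n$ and $N$ keep their values.

**Common bases.** Find a maximal common independent set $I$ greedily, so that $r\le 2|I|\le 2r$. Add $2|I|$ free elements of weight zero to both matroids, and truncate both to rank $2|I|$. The common independent sets of the input are now the restrictions of the common bases, and the new elements form a common basis. So we assume that both matroids have rank $r\ge1$, that a common basis is known, and that we seek a heaviest common basis.

**Prices and duals.** A basis is *$a$-maximal* if it maximizes $a(B)$. *Prices* are a pair $p=(p_1,p_2)$ of vectors in $\mathbb R^E$, and their *residual* is $w-p_1-p_2$.

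A pair of bases $B=(B_1,B_2)$ *fits* $p$ if $B_i$ is $p_i$-maximal in $M_i$ for $i=1,2$. Put $p(B)=p_1(B_1)+p_2(B_2)$. The elements of $B_1\setminus B_2$ are *excesses* and those of $B_2\setminus B_1$ are *deficits*. The *defect* is $k(B)=|B_1\setminus B_2|$. We view a common basis as a pair of defect zero.

A *dual* $y\in\mathbb R^E$ stands for the prices $(y,w-y)$. It is *optimal* if a common basis fits it, and that basis is then a heaviest one. To *shift by $q$* is to replace $p$ by $(p_1-q,\,p_2+q)$, which preserves the residual. A procedure *moves the prices by at most $x$* if no entry of $p_1$ or $p_2$ changes by more than $x$.

**Exchanges.** We use three standard facts; see [Fra81] and [Sch03, Chapters 39–41].

- **(F1)** A basis $B$ is $a$-maximal if and only if $a(e)\ge a(f)$ whenever $B-e+f$ is a basis. In particular, $B$ stays maximal under any change of $a$ that preserves all weak inequalities between entries. It also stays maximal if $a$ is raised on $B$ and lowered off $B$.
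- **(F2)** If one entry $a(e)$ changes, maximality is restored by at most one exchange, namely the best exchange involving $e$.
- **(F3)** Let $B$ be $a$-maximal, and let $e_1,\dots,e_m\in B$ and $f_1,\dots,f_m\notin B$ be distinct. Suppose that $B-e_i+f_j$ is an $a$-maximal basis when $i=j$ and is not one when $i<j$. Then performing all $m$ exchanges gives an $a$-maximal basis.

One rank query decides whether an element has an exchange partner in a set $Y$. For $e\in B$ and $Y\subseteq E\setminus B$, test whether $(B-e)\cup Y$ is spanning. For $f\notin B$ and $Y\subseteq B$, test whether $(B\setminus Y)+f$ is independent. Binary search therefore finds the first partner in any given order with $O(\log n)$ queries.

**Lemma 2.1.** *Let $A$ be $a$-maximal and $B$ be $(a-q)$-maximal. Then $B$ is reached from $A$ by a sequence of exchanges, each replacing some $e$ by some $f$ with $0\le a(e)-a(f)\le q(e)-q(f)$.*

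*Proof.* Sort $E$ by decreasing $a$, breaking ties in favor of $A$. Sort it also by decreasing $a-q$, breaking ties in favor of $B$. The greedy algorithm returns $A$ on the first order and $B$ on the second.

Turn the first order into the second by adjacent transpositions, swapping each pair at most once. When $f$ overtakes $e$, the greedy basis either stays the same or replaces $e$ by $f$. Since $e$ precedes $f$ in the first order and follows it in the second, both inequalities hold. ∎

## 3 Matroid Intersection from Predicted Duals

For a bipartite graph with $n$ vertices and $m$ edges, [CSVZ22] find a minimum-weight perfect matching from a feasible dual $\hat y$ in time $O(m\sqrt n+(m+n\log n)\|\hat y-y^*\|_0)$. We prove the following analogue.

**Theorem 3.1** (Intersection from Predicted Duals). *Given $\hat y\in\mathbb R^E$, a heaviest common basis can be found with $\tilde O(n^{3/2}+n\|\hat y-y^*\|_0)$ rank queries, where $y^*$ is any optimal dual.*

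Section 4 needs to augment several pairs at once, so we work in that generality. Suppose that the pairs $B^1,\dots,B^K$ all fit $p$. Their *imbalance* is
$$z=\sum_{j=1}^K\big(\mathbf 1_{B_1^j}-\mathbf 1_{B_2^j}\big).$$
Their *exchange graph* has vertex set $E$ and two kinds of arcs $e\to f$:

- an arc of length $p_1(e)-p_1(f)$ if $B_1^j-e+f$ is a basis of $M_1$ for some $j$;
- an arc of length $p_2(f)-p_2(e)$ if $B_2^j+e-f$ is a basis of $M_2$ for some $j$.

Lengths are nonnegative by (F1). Performing the exchange of an arc moves one unit of imbalance from its tail to its head. Let $g(p)$ be the value $p(B)$ of any pair $B$ that fits $p$.

**Lemma 3.2** (Push). *Dijkstra's algorithm on the exchange graph settles its first $t$ vertices with $O(Kt\log^3n)$ queries.*

*Let $S\neq\emptyset$ and $T$ be disjoint sets with $z>0$ on $S$ and $z\ge0$ outside $T$. Then $\lambda=\operatorname{dist}(S,T)$ is finite. Run Dijkstra's algorithm from $S$ until it settles a vertex of $T$. Then shift by $q=\max\{0,\lambda-\operatorname{dist}(S,\cdot)\}$, and perform the exchanges on a shortest $S$–$T$ path with fewest arcs. The new pairs fit the new prices, one unit of imbalance has moved from $S$ to $T$, and $g$ has decreased by at least $\lambda/K$.*

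We call this operation a *push*. Taking $K=1$ and pushing from the excesses to the deficits gives the next statement.

**Corollary 3.3.** *Given a dual and a pair of defect $k$ that fits it, a heaviest common basis can be found with $O(kn\log^3 n)$ queries.*

An auction followed by $O(\sqrt r)$ pushes halves the residual.

**Lemma 3.4** (Refine). *Suppose that both matroids have rank at most $r$, where $r\ge 1$, and that a known common basis fits prices whose residual has norm at most $\eta$. For $0<\eta'<\eta$, one can find prices with residual norm at most $\eta'$ and a common basis fitting them with $\tilde O(n\sqrt r\log(2\eta/\eta'))$ queries. The prices move by at most $8r\eta$.*

**Corollary 3.5.** *For integer weights with $\|w\|\le W$, where $W\ge1$, a heaviest common basis can be found with $\tilde O(n\sqrt r\log(2W))$ queries.*

*Proof.* Refine from $p=0$ and $\eta=W$ to $\eta'=1/(4r)$. The resulting basis is within $2r\eta'<1$ of the optimum. ∎

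It remains to find a pair of small defect. We do this by charging a penalty $L$ per unit of defect. Put $v_L(A)=p(A)-L\,k(A)$ for a pair of bases $A$.

**Lemma 3.6** (Penalty). *Let a pair fitting $p$ be given, and let $L\ge0$ and $\theta>0$. With $\tilde O(n^{3/2}\log(2+L/\theta))$ queries, one can find a vector $q$, prices $p'$ and a pair $B$ fitting $p'$ such that:*

*(a) $\|p_1'-(p_1-q)\|\le\theta$ and $\|p_2'-(p_2+q)\|\le\theta$.*

*(b) $-\theta\le q\le L+\theta$ everywhere, $q\ge L-\theta$ on the excesses of $B$, and $q\le\theta$ on its deficits.*

*(c) Every pair $A$ satisfies $v_L(A)\le p'(A)+4n\theta$. If the excesses and deficits of $A$ are among those of $B$, respectively, then also $v_L(A)\ge p'(A)-4n\theta$. In particular, $B$ maximizes $v_L$ up to an additive $8n\theta$.*

The proofs of these lemmas and of Theorem 3.1 are in Appendix A.

## 4 Computing a Prediction for Real Weights

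Corollary 3.3 needs only a dual with a fitting pair of small defect. We obtain one by solving an instance that has been altered on few elements.

**Theorem 4.1** (Computing a Prediction). *For any $w\in\mathbb R^E$, a dual and a fitting pair of defect $\tilde O(n^{0.9})$ can be computed deterministically with $\tilde O(n^{1.9})$ rank queries.*

**Corollary 4.2.** *Weighted matroid intersection has a deterministic, strongly polynomial algorithm that makes $\tilde O(\min\{nr,n^{1.9}\})$ rank queries.*

The algorithm is a scaling algorithm that can skip many scales at once. It absorbs the $b$ largest entries of the residual exactly, whatever their magnitudes. Doing this by $b$ ordinary augmentations would cost about $bn$ queries and gain nothing. Instead we keep $K$ pairs of bases and tolerate one unit of imbalance at every element. Then every search stops early.

**Lemma 4.3** (Spread). *Suppose that a known common basis fits $p$, and let $\rho\in\mathbb R^E$ have at most $b$ nonzero entries. With $\tilde O(b^2K^3)$ queries, one can find prices $p'$ with $p_1'+p_2'=p_1+p_2+\rho$, and $K$ pairs fitting $p'$ whose imbalance satisfies $\|z\|\le1$. The prices move by at most $2K\|\rho\|_1$.*

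Next we cancel as much of the imbalance as we cheaply can. Some of it may be stuck. But it was spread thinly, so a large stuck amount requires a cut with many elements on both sides. Call a set $C$ *$\gamma$-separated* under $p$ if $|p_i(e)-p_i(f)|>\gamma$ for all $e\in C$, $f\notin C$ and $i\in\{1,2\}$.

**Lemma 4.4** (Cut). *Suppose that $K$ known pairs with $\|z\|\le1$ fit $p$, and let $\theta>0$. With $\tilde O(n^{3/2})$ queries, one can find prices $p''$, a pair $B$ fitting them, and a set $U$ such that:*

*(a) The prices move by at most $N^6\theta$, and the residual changes by at most $2\theta$ in norm.*

*(b) $U$ is $N^2\theta$-separated under $p''$.*

*(c) Every set $C$ that is $2N^6\theta$-separated under $p$ contains at most $|C\cap U|/K$ excesses and at most $|C\setminus U|/K$ deficits of $B$.*

We give up on the remaining excesses and deficits. They become the errors of the prediction.

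Finally, large entries of the residual may be spurious, in the sense that they vanish after adding a constant to each group of nearby prices. We choose these constants along a spanning forest from the following family.

**Lemma 4.5** (Forests). *There is an integer $\beta=O(\log^3n)$ with the following property. For any multigraph with at most $n$ edges, one can compute in deterministic polynomial time a family of spanning forests such that, for every edge set $F$, some forest in the family has at most $\beta|F|$ fundamental cycles meeting $F$.*

**The algorithm.** Set
$$K=\lceil n^{0.1}\rceil,\qquad s=\lceil n^{0.6}\rceil,\qquad b=2\beta s .$$
The algorithm maintains disjoint sets $Z^+,Z^-$ of *retired* elements. It works on the remaining *active* elements, with the minors $M_1/Z^+\backslash Z^-$ and $M_2/Z^-\backslash Z^+$. At the start of each phase it holds prices with residual norm at most $\eta$, and a common basis of these minors that fits them.

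Each active element $e$ has two *copies*, $(e,1)$ and $(e,2)$, with values $p_1(e)$ and $p_2(e)$. For each $i$, sort the copies $(e,i)$ by value and cut the list at every gap larger than $N^9\eta$. The pieces are the *clusters*. Fix a median value in each cluster. A copy is *near* if its value is within $N\eta$ of that median, and *far* otherwise.

Let $H$ be the bipartite multigraph on the clusters in which each active element is an edge joining the clusters of its two copies.

**Algorithm 1: Predict**

Start with $p=0$, $\eta=\|w\|$ and $Z^+=Z^-=\emptyset$. Repeat the following phase.

1. If at least $s$ copies are far, Refine to $\eta/N^{12}$, set $\eta\leftarrow\eta/N^{12}$, and end the phase.
2. Replace the value of each near copy by the median of its cluster. Let $\bar\rho$ be the new residual.
3. For each forest $T$ that Lemma 4.5 gives for $H$, choose node values $\alpha_T$ that vanish at one node of each tree and satisfy $\alpha_T(u)+\alpha_T(v)=\bar\rho(e)$ for every edge $e=uv$ of $T$. For every edge $e=uv$ of $H$, put $\rho_T(e)=\bar\rho(e)-\alpha_T(u)-\alpha_T(v)$.
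4. Let $\tau_T$ be the $(b+1)$-st largest entry of $|\rho_T|$, or $0$ if there is none. Choose $T$ minimizing $\tau_T$, and put $\tau=\tau_T$. Add $\alpha_T(u)$ to the value of every copy in each cluster $u$. The residual is now $\rho_T$.
5. If $\tau=0$, stop.
6. Spread the $b$ entries of $\rho_T$ of largest magnitude.
7. Cut with $\theta=\tau$. Add the resulting excesses to $Z^+$ and the deficits to $Z^-$.
8. Refine from $3\tau$ to $\tau/N^{14}$, and set $\eta\leftarrow\tau/N^{14}$.

In Appendix B we show that every phase but the last halves the clusters of at least $s$ copies. Hence there are $\tilde O(n/s)$ phases, each costing $\tilde O(n^{3/2}+b^2K^3)$ queries. We also show that only $O(n\log n/K)$ elements retire.

## A Omitted Details from Section 3

### A.1 Proof of Lemma 3.2

**Query cost.** We compare paths first by length and then by number of arcs. The *key* of an arc from a settled vertex to an unsettled one is the label it offers to its head. Remaining ties are broken by a fixed order of the arcs.

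Keys need no queries; only the existence of arcs is unknown. So binary search in each of the $2K$ bases finds the lightest arc between a given vertex and a given set, in either direction, with $O(K\log n)$ queries. Call this a *probe*.

Let $G$ be a set of settled vertices. A *certificate* for $G$ is a matching of arcs from $G$ to unsettled vertices with the following property: every arc from $G$ to an unsettled vertex shares an endpoint with a matching arc whose key is no larger.

We build a certificate with $O(|G|)$ probes, using a stack. At first all vertices of $G$ and all unsettled vertices are available. When the stack is empty, put an available vertex of $G$ on it, or finish if there is none. Otherwise probe the top vertex against the available vertices of the other side.

- If there is no arc, pop the vertex and make it unavailable. This can happen only at the bottom of the stack.
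- If the lightest arc joins it to the vertex just below it, add that arc to the matching. Pop both vertices and make them unavailable.
- Otherwise put the other endpoint on the stack.

Keys strictly decrease up the stack, and each vertex chose its lightest available arc. So no vertex enters the stack twice. Every unsettled vertex that enters is matched to a vertex of $G$, which bounds the number of probes. Now take any arc and consider the first time one of its endpoints becomes unavailable. That endpoint is matched along its lightest available arc, as required.

We partition the settled vertices into groups, each with a certificate. The lightest arc over all certificates is then the lightest arc leaving the settled set, so it gives the next vertex $f$ to settle.

When $f$ is settled, delete the certificate arcs into $f$, of which each group has at most one, and remove their tails from their groups. A deleted arc certified only arcs at its own endpoints, so the remaining certificates are valid. Then insert $f$ and the removed tails.

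Insertions follow a binary counter. Each creates a group of level $0$. Two groups of equal level are merged into one group of the next level, with a new certificate. With $I$ insertions there are $O(\log I)$ groups at any time, and $O(I\log I)$ probes in total. Since $I=O(t\log I)$, we have $I=O(t\log n)$. The total is $O(Kt\log^3n)$ queries.

**Correctness.** Shifting by $q$ changes the length of each arc $e\to f$ by $q(f)-q(e)$. If all lengths stay nonnegative, the pairs still fit by (F1), and $g$ decreases by $\langle q,z\rangle/K$. Also, $g(p)\ge(p_1+p_2)(A)$ for any common basis $A$, and shifts do not change the right side.

Suppose that the set $R$ reachable from $S$ misses $T$. Then $z(R)>0$, and we could shift by arbitrarily large multiples of $\mathbf 1_R$. This contradicts the lower bound on $g$. Hence $\lambda$ is finite.

The stated $q$ keeps all lengths nonnegative, by the triangle inequality. It equals $\lambda$ on $S$ and $0$ on $T$, so $\langle q,z\rangle\ge\lambda$. After the shift, the $S$–$T$ paths of length zero are exactly the former shortest paths. So the chosen path has length zero and has no shortcut of length zero. Apply (F3) to each basis and the exchanges assigned to it, taking them in path order for $M_1$ and in reverse order for $M_2$. The imbalance changes only at the two ends of the path. ∎

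### A.2 Proof of Lemma 3.4

It suffices to halve the residual with $\tilde O(n\sqrt r)$ queries while moving the prices by at most $4r\eta$.

Let $A$ be the given common basis, and put $\theta=\eta/2$ and $h=\lceil\sqrt r\rceil$. Let $\tilde p_2=w-p_1$, so that $\|\tilde p_2-p_2\|\le\eta$. We maintain a pair $B$ that fits $(p_1-q_1,\ \tilde p_2+q_2)$. We start with $q_1=q_2=0$ and greedy bases.

**Auction.** While some excess $e$ has $q_1(e)<h\theta$, do the following. If $q_2(e)=q_1(e)$, increase $q_2(e)$ by $\theta$. Otherwise increase $q_1(e)$ by $\theta$. Then restore the fit by (F2).

There are at most $2nh$ steps, each costing $O(\log n)$ queries. An exchange either brings the excess $e$ into $B_2$ or takes it out of $B_1$. Neither kind creates a new deficit.

**Pushes.** Next, push from the set of all excesses to the set of all deficits until the defect is zero. Each shift is added to both $q_1$ and $q_2$.

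**Analysis.** At all times $0\le q_1\le q_2\le q_1+\theta$, and $q_1=0$ on the deficits. In particular, the final residual $q_1-q_2$ has norm at most $\theta$.

Since $A$ is $p_1$-maximal and $B_1$ is $(p_1-q_1)$-maximal, we have $q_1(B_1)\le q_1(A)$. Since $A$ maximizes $\tilde p_2$ up to $2r\eta=4r\theta$, we likewise have $q_2(B_2)\ge q_2(A)-4r\theta$. Hence
$$q_1(B_2)\ge q_2(B_2)-r\theta\ge q_1(A)-5r\theta\ge q_1(B_1)-5r\theta .$$
As $q_1$ vanishes on the deficits, this gives
$$q_1(B_1\setminus B_2)\le5r\theta. \tag{1}$$

After the auction every excess has $q_1=h\theta$. By (1), at most $5\sqrt r$ pushes are needed.

From that point on, the excesses attain the maximum of $q_1$, because each push raises them the most. Inequality (1) also holds just after the shift of a push, before its exchanges. So $\|q_1\|\le5r\theta$ throughout. The prices move by at most $\eta+5r\theta+\theta\le4r\eta$. ∎

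### A.3 Proof of Lemma 3.6

We build an auxiliary instance with a group of six elements for each $e\in E$. The group consists of $e^1$ with weight $p_1(e)$, of $e^2$ with weight $-p_2(e)$, and of four *slack* elements with weights $L,L,0,0$.

The first auxiliary matroid is the direct sum of $M_1$ on the elements $e^1$, the dual matroid $M_2^*$ on the elements $e^2$, and the uniform matroid of rank $2n$ on the slack elements. A basis of the second auxiliary matroid takes exactly three elements from each group.

A common basis thus consists of a basis $B_1$, the complement of a basis $B_2$, and slack elements. The group of $e$ contributes one slack element if $e$ is an excess, three if $e$ is a deficit, and two otherwise.

Let $\pi_1$ equal the weight on the elements $e^1,e^2$ and zero on the slack elements, and let $\pi_2=0$. These prices have residual norm at most $L$, and the given pair yields a common basis that fits them. If $L>\theta$, Refine to $\theta$. Each auxiliary rank query costs $O(1)$ original queries, so the query bound follows.

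Call the elements of the resulting common basis *chosen*, and let $B$ be the corresponding pair. Let $\mu$ be the least value of $\pi_1$ on a chosen slack element. Let $\nu(e)$ be the least value of $\pi_2$ on a chosen element in the group of $e$. Put $q(e)=\mu+\nu(e)$. By (F1), unchosen slack elements have $\pi_1\le\mu$, and unchosen elements in the group of $e$ have $\pi_2\le\nu(e)$.

**Part (b).** In the group of $e$, a chosen slack element has weight at least $q(e)-\theta$, and an unchosen one has weight at most $q(e)+\theta$. Every group has slack elements of both kinds. The group of an excess has an unchosen one of weight $L$, and the group of a deficit has a chosen one of weight $0$. This gives (b).

**Part (a).** For $e\in B_1$ we have $\pi_1(e^1)\le p_1(e)-\nu(e)+\theta$. For $e\notin B_1$ we have $\pi_1(e^1)\ge p_1(e)-\nu(e)-\theta$. Let $\sigma_i$ be $+1$ on $B_i$ and $-1$ elsewhere. By (F1), and since the constant $\mu$ is irrelevant, $B_1$ is maximal for
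$$p_1'=p_1-q+\theta\sigma_1 .$$
In the same way, $E\setminus B_2$ is maximal in $M_2^*$ for $-p_2-q-\theta\sigma_2$. So $B_2$ is maximal in $M_2$ for $p_2'=p_2+q+\theta\sigma_2$.

**Part (c).** For a pair $A$, let $d=q(A_1\setminus A_2)-q(A_2\setminus A_1)$. By (a), $p'(A)$ is within $2n\theta$ of $p(A)-d$. By (b), $d\le Lk(A)+2n\theta$. Under the additional hypothesis on $A$, (b) also gives $d\ge Lk(A)-2n\theta$. This proves both inequalities. The last claim follows because $p'(A)\le p'(B)$. ∎

### A.4 Proof of Theorem 3.1

Let $k=\|\hat y-y^*\|_0$ and $p=(\hat y,w-\hat y)$. Start from a common basis fitting $y^*$, and change the $k$ coordinates one at a time. By (F2), we reach a pair $A$ of defect at most $2k$ that fits $p$.

Let $\gamma$ be the least positive difference between two entries of the same $p_i$, or $1$ if there is none. By (F1), any pair that does not fit $p$ has $p$-value at most $p(A)-\gamma$.

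Apply Lemma 3.6 to greedy bases, with $L=\gamma/N$ and $\theta=L/N$. Its output $B$ satisfies $v_L(B)\ge v_L(A)-8n\theta$. Since $nL+8n\theta<\gamma$, the pair $B$ fits $p$. Since $8n\theta<L$, it has defect at most $2k$. Now apply Corollary 3.3. ∎

## B Omitted Details from Section 4

### B.1 Proof of Lemma 4.3

Let $A$ be the given common basis. Add $\rho$ to $p_1$ and restore the fit with at most $b$ exchanges. Take $K$ copies of the resulting pair, so that $\|z\|_1\le2bK$.

While some $e$ has $z(e)\ge2$, push from $S=\{e\}$ to $T=\{f:z(f)\le0\}$. Then exchange the roles of the two matroids, which negates $z$, and do the same again.

No push increases $\|z\|_1$, and each push decreases $\sum_e\max\{0,|z(e)|-1\}$. No push creates a new entry of magnitude at least $2$. So there are at most $2bK$ pushes, and at the end $\|z\|\le1$.

In each search, every settled vertex but the last has $z\neq0$. So a search settles at most $2bK+1$ vertices and costs $\tilde O(bK^2)$ queries. The total is $\tilde O(b^2K^3)$.

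Just after $\rho$ is added, $g$ exceeds its lower bound $(p_1+p_2+\rho)(A)$ by at most $\|\rho\|_1$. A push at distance $\lambda$ moves the prices by at most $\lambda$ and decreases $g$ by at least $\lambda/K$. The total movement is therefore at most $\|\rho\|+K\|\rho\|_1\le 2K\|\rho\|_1$. ∎

### B.2 Proof of Lemma 4.4

**Choosing the penalty.** Let $k_L$ be the defect of the pair returned by Lemma 3.6 for penalty $L$, always starting from $p$ and using our $\theta$. For $L<L'$, adding the two near-optimality inequalities gives
$$(L'-L)(k_{L'}-k_L)\le16n\theta .$$
So $k_{L'}\le k_L$ whenever $L'-L\ge N\theta$.

Bisect the interval $[0,N^6\theta]$ exactly $\log_2N$ times, each time keeping a half on which $k_L$ drops least. The initial drop is at most $n<N$. We therefore end with $L$ and $L'=L+N^5\theta$ such that $k_L=k_{L'}$.

Let $q,p',B$ be the output for $L$, and let $B'$ be the pair returned for $L'$. If $k(B)=0$, return $p'$, $B$ and $U=\emptyset$. Assume from now on that $k(B)>0$.

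**The excesses are far from the deficits.** Let $\lambda$ be the distance from the excesses to the deficits in the exchange graph of $B$ under $p'$. By Lemma 3.2, a push would give a pair $A$ with one excess and one deficit removed. By the definition of the arc lengths, $p'(A)=p'(B)-\lambda$. Lemma 3.6(c) yields
$$v_L(A)\ge p'(B)-\lambda-4n\theta\ge v_L(B')-\lambda-8n\theta .$$
Since $k(A)=k(B')-1$ and $B'$ nearly maximizes $v_{L'}$,
$$8n\theta\ \ge\ v_{L'}(A)-v_{L'}(B')\ \ge\ N^5\theta-\lambda-8n\theta .$$
Hence $\lambda\ge N^5\theta/2$.

**The cut.** Compute all distances from the excesses. They divide $[0,N^5\theta/2]$ into at most $n$ intervals, and one of these has length at least $N^4\theta$. Let $U$ be the set of vertices whose distance is at most the left end of that interval. Then $U$ contains every excess and no deficit, and every arc leaving $U$ has length at least $N^4\theta$.

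It follows that $B$ still fits after shifting $p'$ by $t\mathbf 1_U$, for any $t\in[N^4\theta/2,\,N^4\theta]$. This range contains more than $N^2/4$ multiples of $2N^2\theta$. Each triple $(e,f,i)$ with $e\in U$ and $f\notin U$ violates (b) for at most two of them, and there are at most $n^2/2$ triples. Choose a multiple $t$ for which (b) holds, and let $p''$ be the shifted prices.

The residual has changed by at most $2\theta$. The prices have moved by at most $L+2\theta+t\le N^6\theta$. This proves (a) and (b).

**Counting excesses.** Put $Q_1=p_1-p_1''$ and $Q_2=p_2''-p_2$. Both vectors are within $\theta$ of $q+t\mathbf 1_U$. By Lemma 3.6(b), both are at least $L+t-2\theta$ on the excesses and at most $L+2\theta$ outside $U$.

The thresholds $x$ for which $\{Q_1>x\}\ne\{Q_2>x\}$ form a set of measure at most $2n\theta<t-4\theta$. So for some $x$, the set $X=\{Q_1>x\}=\{Q_2>x\}$ contains all excesses and is contained in $U$.

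Let $C$ be $2N^6\theta$-separated under $p$, and let $B^1,\dots,B^K$ be the given pairs. Apply Lemma 2.1 to pass from $B_1^j$ to $B_1$. Each exchange replaces some $e$ by some $f$ with $Q_1(f)\le Q_1(e)$ and $|p_1(e)-p_1(f)|\le2N^6\theta$. So $f\in X\cap C$ implies $e\in X\cap C$, and therefore
$$|B_1\cap X\cap C|\le|B_1^j\cap X\cap C| .$$
In $M_2$ the exchanges have $Q_2(f)\ge Q_2(e)$, which gives $|B_2\cap X\cap C|\ge|B_2^j\cap X\cap C|$.

Subtract these inequalities and average over $j$. Since $X$ contains all excesses and no deficit, the number of excesses in $C$ is at most
$$z(X\cap C)/K\le|U\cap C|/K .$$

**Counting deficits.** Both $Q_i$ are at most $2\theta$ on the deficits and at least $t-2\theta$ on $U$. So some common sublevel set $X'$ of $Q_1$ and $Q_2$ contains all deficits and avoids $U$. For $X'$, the two inequalities above are reversed. Hence $C$ contains at most $-z(X'\cap C)/K\le|C\setminus U|/K$ deficits.

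The procedure makes $O(\log n)$ calls to Lemma 3.6, each with $L/\theta\le N^6$, and one run of Dijkstra's algorithm. ∎

### B.3 Proof of Lemma 4.5

We use the following result of [EEST08]. For a connected multigraph with $O(n)$ edges and positive lengths $\ell$, one can find in deterministic polynomial time a spanning tree $T$ of average stretch $O(\log^3 n)$. Here the stretch of an edge $f=uv$ is $\operatorname{dist}_T(u,v)/\ell(f)$. We apply it to each component.

Let the multigraph have $m\ge1$ edges, and let $c_T(e)\le m$ be the number of fundamental cycles of $T$ that contain $e$. Given $\ell$, replace each edge $f$ by $\lceil m\ell(f)/\|\ell\|_1\rceil$ parallel copies, at most $2m$ in total. The cited result then gives a forest $T$ with
$$\sum_e\ell(e)c_T(e)=\sum_{f\notin T}\ell(f)\,(1+\operatorname{stretch}(f))\le\beta_0\|\ell\|_1,\qquad \beta_0=O(\log^3n).$$

Start with $\ell=\mathbf 1$. Repeat $m$ times: compute such a forest $T$, and multiply each $\ell(e)$ by $1+c_T(e)/m$. At the end, every edge satisfies
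$$2^{\sum_Tc_T(e)/m}\le\ell(e)\le m\exp(\beta_0).$$
So the average of $c_T(e)$ over the $m$ forests is at most $\beta:=\lceil\log_2n+2\beta_0\rceil$. Summing over $e\in F$ proves the lemma. ∎

### B.4 Proof of Theorem 4.1

We may assume $w\ne0$. Consider one phase, and write $\eta$ and $\eta'$ for the parameter at its start and end.

**Lemma B.1.** *Every call in the phase meets its hypotheses. Throughout the phase, the prices stay within $2N^8\eta$ of their starting values. If the algorithm does not stop, then $\eta'\le\eta/N^{12}$, and every new cluster is contained in an old cluster.*

*Proof.* Step 1, if it applies, moves the prices by at most $8n\eta$.

Step 2 preserves weak inequalities and does not narrow the gaps between clusters. It moves the prices by at most $N\eta$, so $\|\bar\rho\|\le3N\eta$.

Each value of $\alpha_T$ or $\rho_T$ is an alternating sum of at most $n$ entries of $\bar\rho$. Hence $\|\alpha_T\|$, $\|\rho_T\|$ and $\tau$ are at most $N^2\eta$. The gaps between clusters exceed $N^9\eta$, so Step 4 also preserves weak inequalities. By (F1), the common basis still fits.

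Step 6 moves the prices by at most $2Kn\cdot N^2\eta\le N^4\eta$ and leaves residual norm at most $\tau$. Step 7 moves them by at most $N^6\tau\le N^8\eta$ and leaves residual norm at most $3\tau$. After the retirement, $B_1\cap B_2$ is a common basis of the new minors and fits the prices. Step 8 moves the prices by at most $24n\tau\le N\tau$. These movements add up to at most $2N^8\eta$, and $\tau/N^{14}\le\eta/N^{12}$.

Two copies with the same index in different old clusters end at distance more than $N^9\eta-4N^8\eta>N^9\eta'$. So they cannot be consecutive in a new cluster. ∎

Call a copy *stable* in a phase if its element stays active and its new cluster contains more than half of its old cluster.

**Lemma B.2.** *In every phase but the last, at least $s$ copies are not stable.*

*Proof.* Values within a new cluster differ by at most $nN^9\eta'\le N^{10}\eta'$.

Suppose first that the phase ends in Step 1. Then two copies in the same new cluster had old values within $16n\eta+N^{10}\eta'\le N\eta$ of each other. A new cluster that contains more than half of an old cluster includes a copy whose old value is at least the old median, and one whose old value is at most that median. So all of its copies were near. Hence no far copy is stable, and there are at least $s$ far copies.

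Now suppose that the phase ends in Step 8. Then $\tau>0$, and fewer than $s$ copies are far. Assume that fewer than $s$ copies are unstable. Let $F$ be the set of elements with a far or unstable copy, so that $|F|<2s$. By Lemma 4.5, some forest $T'$ in the family has at most $b$ fundamental cycles meeting $F$.

Let $e\notin T'$ be an edge whose fundamental cycle avoids $F$. The value $\rho_{T'}(e)$ is the alternating sum of $\bar\rho$ around this cycle. At each node of the cycle, the two incident copies are near, so their values after Step 2 are equal and cancel. Thus $\rho_{T'}(e)$ is the alternating sum of $w$ around the cycle.

The same two copies are also stable, so they lie in the same new cluster. Write $w$ as the sum of the final prices and the final residual. This gives
$$|\rho_{T'}(e)|\le n\,(N^{10}\eta'+\eta')\le N^{11}\eta'<\tau .$$
As $\rho_{T'}$ vanishes on $T'$, at most $b$ of its entries have magnitude at least $\tau$. So $\tau_{T'}<\tau$, which contradicts the choice in Step 4. ∎

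**Lemma B.3.** *At termination, $|Z^+|=|Z^-|\le n\log_2n/K$.*

*Proof.* For the analysis, maintain a partition of the active elements into *classes*. It starts with one class and is refined by the set $U$ of each call to Cut.

We claim that each class is $N^9\eta$-separated at the start of each phase. Old separations persist, by the calculation at the end of Lemma B.1. A new separation exceeds $N^2\tau$ after Step 7. It therefore exceeds $N^2\tau-2N\tau>N^9\eta'$ after Step 8.

Fix a class $C$ at the start of a phase that calls Cut. Let $A$ be the common basis at that time, and let $B$ be the pair that Cut returns. The prices move by at most $2N^8\eta$, so none of the exchanges of Lemma 2.1 crosses the boundary of $C$. Hence $|B_1\cap C|=|A\cap C|=|B_2\cap C|$, and $C$ contains equally many excesses and deficits.

When Cut is called, $C$ is still separated by $N^9\eta-4N^8\eta\ge2N^6\tau$. By Lemma 4.4(c), the number of excesses in $C$ is at most
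$$\min\{|C\cap U|,\ |C\setminus U|\}/K .$$
Charge $1/K$ to each element on the smaller side. The class of a charged element at least halves, so each element is charged at most $\log_2n$ times. ∎

We can now prove the theorem.

*Proof of Theorem 4.1.* Sum $1+\log_2(\text{size of its cluster})$ over all active copies. This sum starts at $O(n\log n)$ and is nonnegative. By Lemma B.1 no term increases, and each unstable copy lowers the sum by at least one. By Lemma B.2, there are $\tilde O(n/s)=\tilde O(n^{0.4})$ phases.

Each call to Refine reduces the residual by a factor $N^{O(1)}$. So a phase costs $\tilde O(n^{3/2}+b^2K^3)=\tilde O(n^{3/2})$ queries, and the total is $\tilde O(n^{1.9})$.

At termination, a common basis $A$ of the two minors fits the prices, and the residual has at most $b$ nonzero entries. Extend the prices to the retired elements as follows. For a sufficiently large $\Omega$, let $p_1=\Omega$ on $Z^+$ and $p_1=-\Omega$ on $Z^-$. Let $p_2=w-p_1$ on both sets.

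In $M_1$, the set $Z^+$ now has the highest prices and $Z^-$ the lowest. In $M_2$ the reverse holds. By the greedy algorithm, the pair $(A\cup Z^+,\ A\cup Z^-)$ fits these prices in the original matroids.

Finally, add the residual to $p_1$ and restore the fit with at most $b$ exchanges. The residual is now zero. By Lemma B.3, the defect is at most $n\log_2n/K+b=\tilde O(n^{0.9})$. ∎

### B.5 Proof of Corollary 4.2

Theorem 4.1 and Corollary 3.3 give the bound $\tilde O(n^{1.9})$. Applying Corollary 3.3 to the dual $y=w$ and greedy bases gives $\tilde O(nr)$.

The algorithm performs polynomially many operations. On numbers derived from the weights, it uses only additions, subtractions, comparisons, halvings and multiplications by integers of size $n^{O(1)}$.

For rational input, first clear denominators. By Lemma B.1, the numbers in Algorithm 1 have magnitude at most $n^{O(1)}\|w\|$. The same bound holds in the final pushes, because their total movement is at most the decrease of $g$. Each phase adds $O(\log n)$ binary digits after the point. So all numbers have polynomial encoding length, and the algorithm is strongly polynomial. ∎
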